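\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\inv}{^{-1}}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\grad}{grad}

\title[$C^1$ equivalence and blow-analytic equivalence]
{$C^1$ equivalence and blow-analytic equivalence in any number of variables}
\author{Claude}
\date{Autonomous unpublished manuscript}
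\subjclass{Primary: 32S15. Secondary: 14B05, 14P20, 57R45}
\keywords{Blow-analytic equivalence, $C^1$ equivalence, arc-analytic map, weighted blowing-up, Fukui invariant, zeta function}

\begin{document}

\begin{abstract}
We show that $C^1$ equivalent real analytic function germs with isolated singularities are blow-analytically equivalent, in any number of variables. The two variable case is due to Koike and Parusi\'nski. For germs with arbitrary singularities we obtain the same conclusion up to any prescribed order. Consequently the Fukui invariants and the real motivic zeta functions are $C^1$ invariants in every dimension.

The proof rests on a resolution process, defined by iterated Jacobian determinants, each step of which is respected by $C^1$ diffeomorphisms tangent to the identity.
\end{abstract}

\maketitle

Real analytic function germs $f,g:(\R^n,0)\to(\R,0)$ are called \emph{$C^r$ equivalent} when $f=g\circ\sigma$ for a $C^r$ diffeomorphism germ $\sigma$. Bi-Lipschitz equivalence is defined in the same way. All these relations, for $r\ge1$, have continuous moduli. The blow-analytic equivalence of Kuo has none among \emph{isolated singularities}, that is, germs whose gradient has no real zero near the origin except possibly the origin itself: an analytic family of such germs has locally finitely many blow-analytic types \cite{kuo}.

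The two kinds of coordinate change have little in common. A blow-analytic homeomorphism sends analytic arcs to analytic arcs, and need not be Lipschitz. A $C^1$ diffeomorphism almost preserves distances, and may destroy the analyticity of any arc. We compare the equivalence relations that they define.

\subsection{Blow-analytic equivalence}
A proper surjective analytic map of real analytic $n$-manifolds is a \emph{real modification} if it has a complexification that is an open embedding outside a closed nowhere dense set, see \cite{kuo,KP2}. Compositions of blowings-up with smooth nowhere dense centres are examples. A homeomorphism germ $h$ of $(\R^n,0)$ is \emph{blow-analytic} if $h\circ\pi=\tilde\pi\circ\Phi$, where $\pi,\tilde\pi$ are real modifications and $\Phi$ is an analytic isomorphism between their sources. These homeomorphisms form a group \cite{kuo}. If $f=g\circ h$ for such an $h$, then $f$ and $g$ are \emph{blow-analytically equivalent}.

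A map is \emph{arc-analytic} if its composition with every analytic arc is analytic. Two Nash germs are \emph{arc-analytically equivalent} if $f=g\circ h$ for a semialgebraic arc-analytic homeomorphism $h$ whose Jacobian determinant is bounded away from zero. This relation coincides with blow-Nash equivalence \cite{campesato}.

Kuo expected blow-analytic equivalence to be independent of $C^r$ equivalence for $1\le r<\infty$; see the introduction of \cite{KP3}. Koike and Parusi\'nski refuted this in the plane.

\begin{thm}[\cite{KP3}]
Two variable real analytic function germs that are $C^1$ equivalent are blow-analytically equivalent.
\end{thm}

They also found bi-Lipschitz equivalent germs with different Fukui invariants. So the $C^1$ hypothesis cannot be replaced by a bi-Lipschitz one. Their proof goes through Newton--Puiseux roots and the classification by real tree models of \cite{KP2}, and both tools are particular to two variables.

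\subsection{Main results of this paper}
For isolated singularities, the setting of Kuo's finiteness theorem, the implication holds in every dimension.

\begin{thm}\label{main}
Let $f,g:(\R^n,0)\to(\R,0)$ be real analytic germs with isolated singularities, and let $f=g\circ\sigma$ for a $C^1$ diffeomorphism germ $\sigma$. Then $f=g\circ h$ for a blow-analytic homeomorphism $h$.

Moreover, $h$ can be chosen to be an analytic diffeomorphism outside the origin, with $\det Dh(x)\to\det D\sigma(0)$ as $x\to0$. If $f$ and $g$ are polynomials, then they are also arc-analytically equivalent.
\end{thm}

Nothing is assumed about the complex singular loci. For non-isolated singularities we do not claim that the germs themselves are blow-analytically equivalent. We show that they are so up to any finite order.

\begin{thm}\label{jets}
Let $f,g:(\R^n,0)\to(\R,0)$ be arbitrary $C^1$ equivalent real analytic germs. For every $r$ there are polynomials with isolated singularities, having the same $r$-jets as $f$ and $g$ respectively, that are both blow-analytically and arc-analytically equivalent.
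\end{thm}

\begin{cor}\label{zeta}
In any number of variables, $C^1$ equivalent real analytic germs have the same Fukui invariants \cite{fukui} and the same zeta functions of Koike and Parusi\'nski \cite{KP1}, with or without sign. If they are Nash germs, then they also have the same zeta functions of Fichou \cite{fichou} and of Campesato \cite{campesato}.
\end{cor}

\subsection{Organisation of this paper}
In section \ref{invariants} we introduce finite systems of Nash functions whose values are asymptotically preserved by $\sigma$. Each system comes with charts, which replace the horn neighbourhoods of \cite{KP3}. The limit of $f$ in a chart replaces the polynomial that is attached there to a horn. In section \ref{resolution} we refine the systems until this limit is nonsingular. The central point is lemma \ref{rigid}, which says that $\sigma$ still converges to the identity in the refined charts. In section \ref{construction} we define $h$ by one implicit equation and prove theorem \ref{main}. Section \ref{arbitrary} contains the proofs of theorem \ref{jets} and corollary \ref{zeta}.

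Several ideas come from elsewhere. A refinement is in effect a weighted blowing-up. Its lexicographic invariant is modelled on the algorithms of Abramovich, Temkin and W{\l}odarczyk \cite{ATW} and of McQuillan \cite{mcquillan}; see \cite{quek,ABTW} for logarithmic and foliated versions. Unlike those, our weights depend on the Euclidean metric. The use of iterated Jacobians to produce coordinates recalls Kohn \cite{kohn} and Catlin \cite{catlin}. Condition \eqref{strict} below is the archimedean form of Halupczok's notion of risometry \cite{halupczok}. Bradley-Williams and Halupczok \cite{BH} showed that, under suitable hypotheses on a valued field, its risometries preserve motivic measure. This is the closest result to corollary \ref{zeta} that we know of. The additional difficulty here is that $\sigma$ acts neither on analytic arcs nor on complex points.

\subsection{Observations}
After replacing $g$ by $g\circ D\sigma(0)$ we may assume that $D\sigma(0)=\id$, and we do so throughout. Then
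\begin{equation}\label{strict}
\sigma(x)-\sigma(x')=x-x'+o(|x-x'|)\qquad\text{as }x,x'\to0 .
\end{equation}
We shall need three consequences of known results.

\begin{lem}\label{polynomial}
Let $f$ have an isolated singularity and let $P$ be its Taylor polynomial of sufficiently high degree. Then $f=P\circ\tau$, where $\tau$ is a blow-analytic homeomorphism and a $C^1$ diffeomorphism, analytic outside $0$, with $D\tau(0)=\id$.
\end{lem}

\begin{proof}
By \cite{BM2} there is a composition $\pi$ of blowings-up over the origin that makes the maximal ideal and the ideal $(\partial f/\partial x_i)$ principal, with $E=\pi\inv(0)$ a normal crossing divisor. Put $f_s=f+s(P-f)$ and
$$
\xi_s=-(P-f)\grad f_s/|\grad f_s|^2,\qquad 0\le s\le1 .
$$
If $P-f$ vanishes to high order, then locally along $E$ the function $|\grad f_s|^2\circ\pi$ is a unit times a monomial that does not depend on $P$ or $s$. The Jacobian of $\pi$ has the same form. Hence, for a still higher order, $\xi_s$ lifts to an analytic vector field vanishing on $E$. For the same reason $\xi_s$ is $C^1$ with zero $1$-jet at $0$. Its time one map is $\tau$.
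\end{proof}

\begin{lem}\label{blow}
Let $h$ be a semialgebraic homeomorphism germ of $(\R^n,0)$ such that $h$ and $h\inv$ are arc-analytic. Then $h$ is blow-analytic.
\end{lem}

\begin{proof}
By \cite{BM1}, a semialgebraic arc-analytic function becomes analytic after finitely many blowings-up with smooth centres. So there are compositions $\pi,\pi'$ of such blowings-up for which $h\pi$ and $h\inv\pi'$ are analytic. Make the pull-backs of the successive centres of $\pi'$ principal by further blowings-up. We may then assume that $h\pi=\pi'\kappa$ with $\kappa$ analytic.

The identity $(h\inv\pi')\kappa=\pi$ extends to complexifications. Hence $\kappa_\C$ is injective, and so open, outside a closed nowhere dense set. The same then holds for $(h\pi)_\C=\pi'_\C\kappa_\C$. Thus $\tilde\pi=h\pi$ is a real modification, and we take $\Phi=\id$.
\end{proof}

The next lemma is a form of the Bernstein inequality for algebraic functions, cf. \cite{RY}.

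\begin{lem}\label{taylor}
Let $A$ be holomorphic on the polydisc of radius $\delta$ about $0\in\C^n$. Suppose that $P(v,A(v))=0$ for a non-zero polynomial $P$ of degree at most $d$. Let $L$ be a coordinate subspace. Then on the polydisc of radius $\delta/2$ in $L$ we have
$$
|A|\le C(n,d,\delta)\max_{|\gamma|\le d}|\partial^\gamma (A|_L)(0)| .
$$
\end{lem}

\begin{proof}
On a generic affine line $A$ takes a generic value at most $d$ times. By Rouch\'e's theorem, the restriction of $A$ to any line through $0$ is constant or takes every value at most $d$ times. Now apply Biernacki's theorem (\cite{biernacki}, see \cite[Theorem 2.1]{BY}) on the lines of $L$. It states that if $\sum a_js^j$ takes no value more than $d$ times in the unit disc, then $|a_j|\le C(d)j^{2d}\max_{i\le d}|a_i|$ for $j>d$.
\end{proof}

\section{Construction of $C^1$ invariants}\label{invariants}

In sections \ref{invariants}--\ref{construction}, $F,G:(\R^n,0)\to(\R^q,0)$ are polynomial maps such that
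\begin{equation}\label{approx}
G\circ\sigma-F=o(|F|)\qquad\text{as }x\to0 .
\end{equation}
Objects attached to $G$ carry a tilde.

\subsection{Charts along sequences}
By a \emph{sequence} $p=(p_\nu)$ we mean a sequence in $\R^n\setminus\{0\}$ tending to $0$. To avoid passing to subsequences we fix a free ultrafilter on $\N$. Limits are taken along it, and statements are understood for almost all $\nu$. The index $\nu$ is omitted. We write $a\lesssim b$ for $a=O(b)$, and $a\asymp b$ for $a\lesssim b\lesssim a$. If a function is bounded, or tends to $0$, along every sequence, then it has the same property as $x\to0$.

A \emph{chart at $p$} is a sequence of injective holomorphic maps $\Phi$ from a fixed polydisc about $0$ to $\C^n$, real at real points, with $\Phi(0)=p$ and $|\Phi-p|\le|p|/2$. The polydisc may be shrunk at will.

Let $A$ be a function analytic near $p$, possibly depending on $\nu$. We call $A$ \emph{bounded in $\Phi$} if the germs $A\circ\Phi$ extend to uniformly bounded holomorphic functions on a fixed polydisc. By Montel's theorem these have a limit, which we denote by $[A]$. If $[A](0)\ne0$ we call $A$ a \emph{unit}. Boundedness and limits of forms and multivector fields are defined through their coefficients in the coordinates of the chart. Limits commute with differentiation in these coordinates.

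If the differentials $du_1,\dots,du_n$ are bounded and the $[du_i](0)$ are independent, then the $u_i-u_i(p)$ are the coordinates of another chart with the same bounded functions.

\subsection{Systems}
A function is \emph{regular} if it is a quotient of polynomials whose denominator has no zero in a punctured neighbourhood of $0\in\R^n$. Let $\mu_0,\mu_1,\dots$ be finitely many positive functions on such a neighbourhood, each a root of a regular function. A \emph{monomial} is a product $\mu^a=\prod\mu_j^{a_j}$ with $a_j\in\Q$. A function $R\mu^a$ with $R$ regular is \emph{elementary, of exponent $a$}. For $J\subset\{1,\dots,n\}$ put $\partial_J=\bigwedge_{j\in J}\partial/\partial x_j$.

\begin{defn}
A \emph{system for $F$} consists of such functions $\mu_j$, of monomials $w$ and $V_0=1,V_1,\dots,V_n$, and of a finite list $\cT$ formed by all the $\log\mu_j$ and some elementary functions. A chart at $p$ is \emph{adapted} if:
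\begin{enumerate}
\item[(A1)] $F/w$, the functions $\log(\mu_j/\mu_j(p))$ and the elementary members of $\cT$ are bounded;
\item[(A2)] for each $k$ the fields $V_k\partial_J$, $|J|=k$, are bounded, and at least one of their limits is non-zero at $0$;
\item[(A3)] the covectors $[dT](0)$, $T\in\cT$, span the cotangent space.
\end{enumerate}
\end{defn}

By (A3), all adapted charts at $p$ have the same bounded functions. By (A1), a monomial divided by its value at $p$ is a unit.

\begin{defn}\label{pair}
Consider a system for $F$ and a system for $G$, indexed in the same way and with the same exponents. They form a \emph{$\sigma$-pair} if $\tilde T\circ\sigma-T\to0$ for all $T\in\cT$, and if for every sequence $p$ there are adapted charts $\Phi$ at $p$ and $\tilde\Phi$ at $\sigma p$ such that
\begin{enumerate}
\item $\tilde\Phi\inv\sigma\Phi$ is defined on a fixed real cube about $0$ and tends there uniformly to the identity;
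\item $[V_k\partial_J]=[\tilde V_k\partial_J]$ for all $k$ and $|J|=k$.
\end{enumerate}
Such charts are called \emph{matching}.
\end{defn}

By a degree argument $\Phi\inv\sigma\inv\tilde\Phi$ also tends to the identity on a cube, so the notion is symmetric in $F$ and $G$. Note that $(\tilde\mu^a\circ\sigma)/\mu^a\to1$ for every $a$.

\begin{example}\label{initial}
Take on both sides $\mu_0=|x|$, $w=1$, $V_k=|x|^k$, and let $\cT$ consist of $\log|x|$ and the $x_i/|x|$. By \eqref{strict} the charts $p+|p|v$ and $\sigma p+|p|v$ are matching. We call this the \emph{initial pair}.
\end{example}

For $e_1,\dots,e_k\in\Q^n$ define the \emph{bracket}
$$
\{A_1,\dots,A_k\}_{e_1,\dots,e_k}=V_k\det(\partial_{e_j}A_i).
$$
We write $\{\cdots\}_J$ when the $e_j$ are the standard basis vectors indexed by $J$. An \emph{expression} is a formula obtained from the components $F_l/w$ and the members of $\cT$ by iterating brackets. There are countably many expressions. Each defines a function $A$, and the same formula for $G$ defines a function $\tilde A$.

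\begin{lem}\label{matched}
For a $\sigma$-pair, let $A$ be an expression other than a $\log\mu_j$. Then $A$ and $\tilde A$ are elementary of the same exponent. In matching charts they are bounded and $[A]=[\tilde A]$. In particular $A$ is bounded near $0$ and $\tilde A\circ\sigma-A\to0$.
\end{lem}

\begin{proof}
The forms $d\log\mu_j$ have regular coefficients, which gives the first claim. By \eqref{approx} and definition \ref{pair} we have $[F/w]=[G/\tilde w]$ and $[dT]=[d\tilde T]$, and $[T]=[\tilde T]$ for elementary $T\in\cT$. The rest follows by induction from condition (2).
\end{proof}

\subsection{Triangular frames}
In this subsection we use only (A2) and the fact that the $V_k/V_k(p)$ are units. Put $\rho_k=V_k/V_{k-1}$. These numbers are, up to bounded factors, the Euclidean widths of the chart. Given functions $u_i$ with bounded differentials and vectors $e_i\in\Q^n$, put
\begin{equation}\label{Dk}
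D_k=\{u_1,\dots,u_{k-1},\,\cdot\,\}_{e_1,\dots,e_k},\qquad \Delta_k=D_ku_k,\qquad\Delta_0=1 .
\end{equation}
Each $D_k$ is a bounded vector field that annihilates $u_1,\dots,u_{k-1}$.

\begin{lem}\label{frames}
\begin{enumerate}
\item $\rho_1(p)\lesssim\dots\lesssim\rho_n(p)$.
\item If $\Delta_{k-1}$ is a unit, then $[D_k](0)\neq0$ for some choice of $e_k$.
\item Let $\Delta_1,\dots,\Delta_n$ be units, and let $x$ denote the linear coordinates dual to $e_1,\dots,e_n$. Then the $[D_k]$ form a frame, and $[D_1],\dots,[D_k]$ span an involutive distribution for each $k$. The Euclidean length of $D_k$ is $O(\rho_k)$. For $|J|=k$,
\begin{equation}\label{expand}
V_k\partial_J=\sum_{|I|=k}\frac{V_k}{\rho_I}\,b_{JI}D_I,\qquad \rho_I=\prod_{i\in I}\rho_i,\quad D_I=\bigwedge_{i\in I}D_i .
\end{equation}
Here $V_k/\rho_I$ is bounded, and $b_{JI}$ is a universal polynomial in the $1/\Delta_i$ and brackets of the form $\{u_1,\dots,u_i\}$.
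\end{enumerate}
\end{lem}

\begin{proof}
Let $B=D\Phi(0)\inv$. By (A2), the largest $k\times k$ minor of $B$ has size $\asymp1/V_k(p)$. Hence the $k$-th largest singular value of $B$ is $\asymp1/\rho_k(p)$. This gives (1).

For (2), the kernel of $du_1,\dots,du_{k-1}$ at $p$ has codimension $k-1$. So it contains a Euclidean unit vector $\xi$ with $|B\xi|\gtrsim1/\rho_k(p)$. Complete $e_1,\dots,e_{k-1}$ to a rational basis, with dual coordinates $x$. The fields
$$
D^{(j)}=\{u_1,\dots,u_{k-1},\,\cdot\,\}_{e_1,\dots,e_{k-1},e_j},\qquad j\ge k,
$$
span the kernel, and $D^{(j)}x_i=\rho_k\Delta_{k-1}\delta_{ij}$ for $i\ge k$. Therefore $\rho_k(p)\xi$ is a combination of the $D^{(j)}(p)$ with bounded coefficients. One of the $[D^{(j)}](0)$ is thus non-zero.

For (3), the matrix $(D_ku_i)$ is triangular with units on the diagonal, so the $[D_k]$ form a frame. The matrix $(D_kx_j/\rho_k)$ has zero entries for $j>k$ and diagonal entries $\Delta_{k-1}$. Its other entries are, up to sign, brackets of $u_1,\dots,u_{k-1}$. This bounds the length of $D_k$, and inversion of the matrix gives \eqref{expand}. By (1), $V_k/\rho_I$ is bounded. Finally, $D_1,\dots,D_k$ span the same distribution as $\partial/\partial x_1,\dots,\partial/\partial x_k$, and involutivity passes to the limit.
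\end{proof}

\subsection{The type of a sequence}
We order $\Q_{\ge0}^n$ lexicographically. For $c\in\Q_{\ge0}^n$ put $c_I=\sum_{i\in I}c_i$ and $s_k(c)=c_1+\dots+c_k$. The \emph{weight} of an expression is defined by $\wt_c(F_l/w)=1$, by $\wt_cT=0$ for $T\in\cT$, and by
$$
\wt_c\{A_1,\dots,A_k\}=\sum_i\wt_cA_i-s_k(c).
$$

\begin{defn}
A \emph{ladder of type $c$} consists of a basis $e_1,\dots,e_n$ of $\Q^n$ and expressions $u_1,\dots,u_n$ with the following property. For each $k$, either $c_k=0$ and $u_k\in\cT$, or $c_k>0$ and, in the notation \eqref{Dk},
\begin{equation}\label{ladder}
u_k=D_k^{m-1}D_{k-1}^{\alpha_{k-1}}\cdots D_1^{\alpha_1}(F_l/w),\qquad m\ge1,\quad mc_k+\sum_{i<k}\alpha_ic_i=1 .
\end{equation}
The ladder is \emph{valid at $p$} if $\Delta_1,\dots,\Delta_n$ are units at $p$.
\end{defn}

By induction, $D_k$ lowers $\wt_c$ by $c_k$, $\wt_cu_k=c_k$ and $\wt_c\Delta_k=0$. If $c'<c$, and $k$ is the first index at which they differ, then the same induction gives
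\begin{equation}\label{positive}
\wt_{c'}\Delta_k=m(c_k-c'_k)>0 .
\end{equation}
For fixed $c_1,\dots,c_{k-1}$, the number $1-\sum_{i<k}\alpha_ic_i$ takes only finitely many positive values. Hence every non-empty set of possible values of $c_k$ has a largest element. In particular, \emph{there is no infinite strictly increasing sequence of types}.

Give the weights $c_i$ to analytic coordinates $z_i$ at the origin of the polydisc. Let $\ord_c$ be the resulting order of a power series. We extend it to multivector fields by giving $\partial/\partial z_i$ the weight $-c_i$. We say that $c$ is \emph{realised at $p$} if, for some such coordinates,
\begin{equation}\label{realised}
\ord_c[F_l/w]\ge1,\qquad \ord_c[V_k\partial_J]\ge-s_k(c)\qquad\text{for all }l,k,J .
\end{equation}
By induction on the expression $A$, this implies
\begin{equation}\label{vanish}
\ord_c[A]\ge\wt_cA,\qquad\text{so that }A(p)\to0\text{ whenever }\wt_cA>0 .
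\end{equation}

\begin{prop}\label{type}
Suppose that $(F/w)(p)\to0$. Then there is a unique $c(p)$ that is realised at $p$ and is the type of a ladder valid at $p$. It is the smallest vector realised at $p$, and the largest type of a ladder valid at $p$.
\end{prop}

\begin{proof}
By \eqref{positive} and \eqref{vanish}, a realised vector is never smaller than the type of a valid ladder. So only existence needs proof. Write $D^\alpha=D_k^{\alpha_k}\cdots D_1^{\alpha_1}$ for $\alpha\in\N^k$. We choose $e_k,c_k,u_k$ inductively so that $\Delta_k$ is a unit and
\begin{equation}\label{Pk}
[D^\alpha(F_l/w)](0)=0\qquad\text{for all $l$ and all }\alpha\in\N^k\text{ with }c\cdot\alpha<1 .
\end{equation}
For $k=0$ this is the hypothesis.

For each $e_k$ with $[D_k](0)\ne0$, consider the numbers $(1-c\cdot\alpha)/m$, where $\alpha\in\N^{k-1}$, $c\cdot\alpha<1$, and some $D_k^mD^\alpha(F_l/w)$ is a unit. Here $m\ge1$ by induction. Let $c_k(e_k)$ be the largest of these numbers, or $0$ if there are none. Such vectors $e_k$ exist by lemma \ref{frames}. Choose one that maximises $c_k(e_k)$, and let $c_k$ be the maximum. If $c_k>0$, define $u_k$ by \eqref{ladder} with indices that attain it. If $c_k=0$, use (A3) to choose $u_k\in\cT$ with $D_ku_k$ a unit. Then \eqref{Pk} holds for $k$. After $n$ steps we have a valid ladder.

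Introduce coordinates $z$ by the parametrisation
$$
z\mapsto\exp(z_1[D_1])\circ\dots\circ\exp(z_n[D_n])(0).
$$
Then $\partial_z^\alpha[A](0)=[D^\alpha A](0)$ for every bounded $A$. So \eqref{Pk} gives the first half of \eqref{realised}. By involutivity, $[D_1],\dots,[D_k]$ span the same distribution as $\partial/\partial z_1,\dots,\partial/\partial z_k$.

The relation $\rho_i(p)\asymp\rho_j(p)$ divides $\{1,\dots,n\}$ into intervals, which we call blocks. We claim that \emph{$c$ is non-increasing on each block}. Suppose that $k,k+1$ lie in one block and $c_{k+1}>c_k$. Then some $D_{k+1}^mD_k^aA$ is a unit, where $A=D^\alpha(F_l/w)$, $\alpha\in\N^{k-1}$, and
$$
b:=1-c\cdot\alpha=ac_k+mc_{k+1}>(a+m)c_k .
$$
Let $E$ be defined as $D_k$, with $e_{k+1}$ in place of $e_k$. The fields $D_k,D_{k+1}$ span the tangent planes to the level surfaces of $(u_1,\dots,u_{k-1},x_{k+2},\dots,x_n)$, and $E$ is tangent to these surfaces. So the three limit fields are tangent to one surface $S$ through $0$.

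Comparing the derivatives of $x_k$ and $x_{k+1}$, and using $\rho_{k+1}\asymp\rho_k$, we see that $D_{k+1}$ is a combination of $D_k$ and $E$ with bounded coefficients. Hence $[D_k](0)$ and $[E](0)$ span $T_0S$. The restriction $[A]|_S$ vanishes at $0$ to an order $m'$ with $1\le m'\le a+m$. Therefore $(D_k+\tau E)^{m'}A$ is a unit for a generic $\tau\in\Q$. This gives $c_k(e_k+\tau e_{k+1})\ge b/m'>c_k$, contrary to the choice of $e_k$. The claim follows.

Let $\{k'+1,\dots,k''\}$ be the block of $k$. In \eqref{expand} the limit of $V_k/\rho_I$ vanishes identically unless
$$
\{1,\dots,k'\}\subset I\subset\{1,\dots,k''\}.
$$
For such $I$, the field $[D_I]$ is a combination of fields $\bigwedge_{i\in I'}\partial/\partial z_i$ with $I'$ subject to the same inclusions. By the claim $c_{I'}\le s_k(c)$. This is the second half of \eqref{realised}.
\end{proof}

\begin{lem}\label{compact}
Suppose that $(F/w)(p)\to0$ for some $p$. Then the vectors $c(p)$ have a minimum $c$. Moreover, there are a finite set $\cA_0$ of expressions of positive $c$-weight and a finite set $\Lambda$ of ladders of type $c$ with the following property: if all members of $\cA_0$ tend to $0$ along $p$, then some ladder of $\Lambda$ is valid at $p$.
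\end{lem}

\begin{proof}
Map $x$ to the family of values $A(x)$ of all expressions other than the $\log\mu_j$. Let $\Omega$ be the cluster set of this map at $0$, in a countable product of compact intervals. It is compact, and each of its points is the limit along a sequence. The validity of a given ladder is an open condition on $\Omega$.

For each point of the closed set $\{F/w=0\}\subset\Omega$, choose a sequence $p$ that represents it and a ladder of type $c(p)$ valid at $p$. Finitely many of the validity sets cover this closed set. By proposition \ref{type}, the least of the corresponding types is the minimum $c$.

If $c(p)>c$, then by \eqref{positive} some expression of positive $c$-weight is a unit at $p$. The same is true if $(F/w)(p)\not\to0$. So $\Omega$ is covered by the sets $\{A\neq0\}$ with $\wt_cA>0$ and the validity sets of ladders of type $c$. Take a finite subcover.
\end{proof}

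\section{Simultaneous resolution of $C^1$ equivalent germs}\label{resolution}

We say that a function germ has a \emph{critical zero} at $0$ if it vanishes there together with its differential.

\begin{prop}\label{resolve}
Suppose that either
\begin{enumerate}
\item[(a)] $F$ and $G$ have an isolated zero at the origin, or
\item[(b)] $q=1$, and $F$ and $G$ have isolated singularities.
\end{enumerate}
Then finitely many refinements, as defined below, lead from the initial pair to a $\sigma$-pair with the following property along every sequence. In case \textup{(a)}, $[F/w](0)\ne0$. In case \textup{(b)}, $[F/w]$ has no critical zero at $0$.
\end{prop}

\subsection{Refinement of a pair}
Consider a $\sigma$-pair that does not have this property. Let $c,\cA_0,\Lambda$ be given by lemma \ref{compact}, and write $\wt=\wt_c$, $s_k=s_k(c)$. In case (b) we have $c_1<1$. Indeed, otherwise $c_1(p)=1$ for all $p$ with $(F/w)(p)\to0$, and $D_1(F/w)$ is a unit at each of them.

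Fix a ladder in $\Lambda$. Split $u=(u',u'')$, where $u'$ collects the $u_i$ with $c_i>0$. The operator
$$
Y_i=\{u_1,\dots,u_{i-1},\,\cdot\,,u_{i+1},\dots,u_n\}_{e_1,\dots,e_n}=\Delta_n\,\partial/\partial u_i
$$
lowers the weight by $c_i$. Let $B$ run through the expressions
\begin{equation}\label{B}
F_l/w,\ \text{of weight }1,\qquad\{u_I\}_J,\ \text{of weight }c_I-s_k\quad(|I|=|J|=k),
\end{equation}
where $u_I=(u_i)_{i\in I}$. Let $\beta$ run through the finitely many multi-indices in the variables $u'$ with $c\cdot\beta<\wt B$.

The function $\partial_u^\beta B$ is Nash on $\{\Delta_n\ne0\}$. Let $u^*$ be $u$ with each $\log\mu_j$ replaced by $\mu_j$. For dimension reasons there is a non-zero polynomial $P$ with $P(u^*,\partial_u^\beta B)=0$. Let $d$ bound the degrees of these polynomials, for all ladders in $\Lambda$ and for both $F$ and $G$.

Let $\cA$ be the finite set of the following expressions, all of positive weight:
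\begin{itemize}
\item the members of $\cA_0$, the $F_l/w$, and in case (b) the $\{F/w\}_J$ with $|J|=1$;
\item for each ladder in $\Lambda$, the members of $u'$;
\item for each ladder in $\Lambda$, the $Y^{(\beta,\gamma)}B$, where $B,\beta$ are as above and $\gamma$ is a multi-index in $u''$ with $|\gamma|\le d$.
\end{itemize}
Put
\begin{equation}\label{mu}
\mu=\Big(\sum_{A\in\cA}A^{M/\wt A}\Big)^{1/M},
\end{equation}
where $M$ is so divisible that all the exponents $M/\wt A$ are even integers and all the summands are regular. Define $\tilde\mu$ by the same formula. By (a) or (b), both functions are positive on a punctured neighbourhood of $0$. By lemma \ref{matched} they are bounded and $\tilde\mu\circ\sigma-\mu\to0$.

The \emph{refinement} is obtained by adjoining $\mu$ to the $\mu_j$ and setting
$$
w'=w\mu,\qquad V'_k=V_k\mu^{s_k},\qquad\cT'=\cT\cup\{\log\mu\}\cup\{A/\mu^{\wt A};\,A\in\cA\},
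$$
and likewise for $G$.

\begin{example}
Let $F=x^2-y^3$ and $r=|(x,y)|$. The first refinement has $c=(0,0)$. It keeps the charts and gives $w\asymp r^2$. The second has $c=(\frac12,0)$, attained along the sequences tangent to the $y$-axis, and $\mu\asymp x^2/r^2+r$. The new charts have widths $|x|+r^{3/2}$ and $r$. The thinnest ones fill a horn neighbourhood of exponent $\frac32$.
\end{example}

\subsection{Rescaled charts}
In this subsection and the next, $p$ is a sequence with $\mu(p)\to0$. Some ladder of $\Lambda$ is valid at $p$, and we fix any such ladder. By lemma \ref{matched} it is also valid for $G$ at $\sigma p$. Put
$$
\lambda=\max(\mu(p),\tilde\mu(\sigma p))\to0 .
$$
The \emph{rescaled chart} at $p$ is the one with coordinates
\begin{equation}\label{rescaled}
v_i=(u_i-u_i(p))/\lambda^{c_i}.
\end{equation}
The \emph{rescaled data} are obtained by replacing $w$ by $\lambda w$ and $V_k$ by $\lambda^{s_k}V_k$, and keeping $\cT$. Since $\lambda$ is a constant for each $\nu$, this replaces every expression $A$ by $A/\lambda^{\wt A}$. We do the same for $G$ at $\sigma p$, with the same $\lambda$.

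\begin{lem}\label{bounded}
The rescaled data satisfy \textup{(A1)} and \textup{(A2)} in the rescaled chart, both for $F$ and for $G$.
\end{lem}

\begin{proof}
The coefficients of $\lambda^{s_k}V_k\partial_J$ in the coordinates $v$ are $\lambda^{s_k-c_I}\{u_I\}_J$. The units $\Delta_k$ have weight $0$ and are not changed, which gives the non-vanishing in (A2). So it suffices to show that $B=O(\lambda^b)$ on the rescaled chart, for each $B$ in \eqref{B} of weight $b>0$.

In the old chart, with coordinates $u-u(p)$, expand
$$
B=\sum_\beta B_\beta(u'')\,(u'-u'(p))^\beta .
$$
By the Cauchy inequalities, the terms with $c\cdot\beta\ge b$ add up to $O(\lambda^b)$ on a fixed polydisc in the variables $v$.

Let $c\cdot\beta<b$. The operator $Y^\alpha$ equals $\Delta_n^{|\alpha|}\partial_u^\alpha$ plus a combination, with bounded coefficients, of the $\partial_u^{\alpha'}$ with $\alpha'\ne\alpha$ and $\alpha'\le\alpha$ componentwise. Invert these relations. By \eqref{mu}, $|A(p)|\le\lambda^{\wt A}$ for $A\in\cA$, and so
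$$
\partial^\gamma B_\beta(u''(p))=O(\lambda^{b-c\cdot\beta})\qquad\text{for }|\gamma|\le d .
$$
Replace each coordinate $\log(\mu_j/\mu_j(p))$ by $\mu_j/\mu_j(p)-1$. This fixed change of the variables $u''-u''(p)$ preserves the estimates, and the new coordinates are affine functions of $u^*$. Lemma \ref{taylor} now gives $B_\beta=O(\lambda^{b-c\cdot\beta})$ on a fixed polydisc. Hence the remaining terms are $O(\lambda^b)$ too.
\end{proof}

\subsection{$C^1$ invariance of rescaled charts}

\begin{lem}\label{rigid}
In the rescaled charts $\sigma$ tends to the identity, uniformly on a real cube. The rescaled fields $\lambda^{s_k}V_k\partial_J$ have the same limits for $F$ and for $G$, and so do the rescaled expressions other than the $\log\mu_j$.
\end{lem}

\begin{proof}
In this proof $\Phi$, $w$, $V_k$, $\rho_k$, $D_k$ and all expressions refer to the rescaled chart and data. Thus $v=u-u(p)$ and $\tilde v=\tilde u-\tilde u(\sigma p)$. Lemma \ref{frames} applies, by lemma \ref{bounded}. We use the linear coordinates $x$ dual to $e_1,\dots,e_n$.

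Choose an open real cube $Q$ about $0$ so small that, on a complex neighbourhood of its closure, the data are bounded in both charts and the $\Delta_k,\tilde\Delta_k$ are bounded away from $0$. Call a sequence $p'$ \emph{inner} if $p'\in\Phi(Q)$, $\sigma p'\in\tilde\Phi(Q)$, and the limits of $v(p')$ and $\tilde v(\sigma p')$ lie in $Q$. Say that $A$ \emph{agrees} if $\tilde A(\sigma p')-A(p')\to0$ for all inner $p'$.

Expressions of weight $0$ are not changed by rescaling. So they agree, by definition \ref{pair} and lemma \ref{matched}. The $F_l/w$ are bounded, so they agree by \eqref{approx}.

\smallskip
\emph{Claim. If $u_1,\dots,u_{k-1}$ and an expression $A$ agree, then $D_kA$ agrees.}
\smallskip

Put $r=\rho_k(p)$ and consider
$$
\Theta=(u_1,\dots,u_{k-1},x_k/r,\dots,x_n/r).
$$
Define $\tilde\Theta$ in the same way, with the same $r$. These maps are local diffeomorphisms. The coordinate vector fields of $\Theta$ are
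$$
\frac{\{u_1,\dots,\,\cdot\,,\dots,u_{k-1}\}_{e_1,\dots,e_{k-1}}}{\Delta_{k-1}}
\quad\text{and}\quad
\frac{r\,\{u_1,\dots,u_{k-1},\,\cdot\,\}_{e_1,\dots,e_{k-1},e_j}}{\rho_k\Delta_{k-1}},\ \ j\ge k,
$$
where in the first formula the dot replaces one of the $u_i$. They are bounded in the chart, and so are those of $\tilde\Theta$. Let $E=rD_k/(\rho_k\Delta_{k-1})$ be the $k$-th one, and $\tilde E$ its analogue.

Let $p'$ be inner. Since the inverse differential of $\tilde\Theta\circ\tilde\Phi$ is bounded, we can lift radial segments. This gives an inverse branch $\Xi$ of $\tilde\Theta$ on a closed real ball $K$ of fixed radius $\eta$ about $\tilde\Theta(\sigma p')$, sending the centre to $\sigma p'$. In the coordinates $\tilde v$, the map $\Xi$ is uniformly Lipschitz and takes values in a fixed compact subset of $Q$.

Let $\gamma(s)$ and $\tilde\gamma(s)$ be the integral curves of $E$ and $\tilde E$ through $p'$ and $\sigma p'$. Fix $s_0<\eta/2$ so small that $v(\gamma(s))$ stays in a fixed compact subset of $Q$ for $|s|\le s_0$. The field $E$ has Euclidean length $O(r)$. So \eqref{strict} gives
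$$
\sigma\gamma(s)-\sigma p'=\gamma(s)-p'+o(r).
$$
Take any sequence of real $s$ with $|s|\le s_0$ and $\sigma\gamma(s)\in\Xi(K)$. Then $\gamma(s)$ is inner. The functions $u_1,\dots,u_{k-1}$ agree and are constant on $\gamma$. Therefore
\begin{equation}\label{theta}
\tilde\Theta(\sigma\gamma(s))=\tilde\Theta(\sigma p')+s\epsilon_k+o(1)=\tilde\Theta(\tilde\gamma(s))+o(1),
\end{equation}
where $\epsilon_k$ is the $k$-th standard vector. Applied to a first exit time, \eqref{theta} shows that $\sigma\gamma$ never reaches $\Xi(\partial K)$. So \eqref{theta} holds for all $|s|\le s_0$. Applying $\Xi$, we get $\tilde v(\sigma\gamma(s))-\tilde v(\tilde\gamma(s))\to0$.

Since $A$ agrees and $d\tilde A$ is bounded, $\tilde A(\tilde\gamma(s))-A(\gamma(s))\to0$ for real $s$. These differences are uniformly bounded holomorphic functions of $s$ on a fixed disc. Hence their derivatives at $0$ tend to $0$, that is, $EA$ agrees. The factor $\rho_k\Delta_{k-1}/r$ is bounded and agrees. The claim follows.

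\smallskip
By the claim and \eqref{ladder}, $u_1,\dots,u_n$ agree, one after another. As $p$ is inner, $\tilde v(\sigma p')-v(p')\to0$ for all inner $p'$. A first exit argument along the segments from $0$ now shows that $\sigma\Phi(\frac12Q)\subset\tilde\Phi(\frac34Q)$. Thus every sequence in $\Phi(\frac12Q)$ is inner, and $\tilde\Phi\inv\sigma\Phi\to\id$ uniformly on $\frac12Q$.

Consequently bounded functions that agree have equal limits. By the claim this applies to all $D_ku_i$, so $[D_k]=[\tilde D_k]$. The coefficients in \eqref{expand} agree as well: the $b_{JI}$ are built from expressions of weight $0$, and $V_k/\rho_I$ is a bounded constant multiple of a monomial. Hence $[V_k\partial_J]=[\tilde V_k\partial_J]$. The statement on expressions follows as in lemma \ref{matched}.
\end{proof}

\subsection{End of proof of proposition \ref{resolve}}
We show that the refinement is a $\sigma$-pair, and that its types satisfy $c'(p)>c$ whenever they are defined. This suffices, since types cannot increase indefinitely.

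Suppose first that $\mu(p)\not\to0$. Then $\mu$ and $\tilde\mu$ are units with the same limit in the old matching charts. These charts are therefore matching for the refinement, and the new members of $\cT'$ satisfy $\tilde T(\sigma p)-T(p)\to0$. The objects in \eqref{realised} are multiplied by units, so $c'(p)=c(p)\ge c$. Some member of $\cA$ is a unit, so $c(p)\ne c$ by \eqref{vanish}.

Suppose now that $\mu(p)\to0$, and use the rescaled charts. By \eqref{mu}, $(\mu/\lambda)^M$ is a polynomial in rescaled expressions. By lemmas \ref{bounded} and \ref{rigid}, it is bounded and has the same limit as $(\tilde\mu/\lambda)^M$. By the choice of $\lambda$, this limit equals $1$ at $0$. Thus $\mu/\lambda$ and $\tilde\mu/\lambda$ are units with the same limit.

The functions $w'$, $V_k'$ and $A/\mu^{\wt A}$ differ from the rescaled ones by powers of this unit. This gives (A1), (A2) and the conditions of definition \ref{pair} along $p$. For $c_i>0$,
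$$
u_i/\lambda^{c_i}=(u_i/\mu^{c_i})\exp\big(c_i\log(\mu/\lambda)\big).
$$
So every $dv_i$ is a combination of the $dT$, $T\in\cT'$, with bounded coefficients, and (A3) holds.

Finally, let $c'=c'(p)$ be defined. Then \eqref{realised} holds, with $c'$ in place of $c$, for the rescaled data as well. Hence $A(p)/\lambda^{\wt_cA}\to0$ for every old expression $A$ with $\wt_{c'}A>0$. If $c'<c$, then by \eqref{positive} this applies to some unit $\Delta_k$, which is absurd. If $c'=c$, it applies to all of $\cA$ and gives $\mu(p)/\lambda\to0$, which is absurd too. Thus $c'>c$.
\qed

\section{$C^1$ equivalent isolated singularities are blow-analytically equivalent}\label{construction}

\begin{prop}\label{homeo}
Consider a $\sigma$-pair obtained from the initial pair by refinements. Let $\varphi,\psi$ be polynomials vanishing at $0$. Suppose that, in matching charts along every sequence, $\varphi/w$ and $\psi/\tilde w$ are bounded and have the same limit, and that this limit has no critical zero at $0$.

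Then $\varphi$ and $\psi$ have isolated singularities, and $\varphi=\psi\circ h$ for a semialgebraic homeomorphism germ $h$. Moreover, $h$ is an analytic diffeomorphism outside $0$, $\det Dh\to1$, and both $h$ and $h\inv$ are arc-analytic.
\end{prop}

\subsection{The metric of a system}
By (A3), $\sum_{T\in\cT}dT^2$ is a Riemannian metric on a punctured neighbourhood of $0$. Its coefficients are Nash. In an adapted chart it is uniformly equivalent to the standard metric of a small cube. In this section norms $\|\cdot\|$ and distances refer to this metric, or to its analogue for $G$. Thus a sequence is at distance $o(1)$ from $p$ exactly when it is of the form $\Phi(v)$ with $v\to0$.

\begin{lem}\label{gradient}
$\|d\varphi\|/w$ is bounded away from zero near the origin.
\end{lem}

\begin{proof}
Otherwise it tends to $0$ along a semialgebraic curve $x(t)\to0$, $t>0$. Since there is no critical zero, $\varphi/w$ has a non-zero limit along this curve. The Puiseux expansions of the $\mu_j(x(t))$ and of the bounded members of $\cT$ show that $\|tx'(t)\|$ is bounded. Hence $t\frac{d}{dt}\varphi(x(t))=o(w)=o(\varphi(x(t)))$. But the quotient of $t\frac{d}{dt}\varphi(x(t))$ by $\varphi(x(t))$ tends to the order of $\varphi(x(t))$, which is positive.
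\end{proof}

We shall solve equations by the following principle.

\begin{lem}\label{solve}
Let $H(s,z)=0$ be $n$ analytic equations in $z\in\R^n\setminus\{0\}$, with a small parameter $s\neq0$. Let $z_0(s)\ne0$ be continuous and tend to $0$. Suppose that along every sequence $s\to0$, after multiplication by an invertible matrix function, $H$ is bounded in an adapted chart at $z_0(s)$ and $[H]$ has a non-degenerate zero at $0$.

Then there is $\eta>0$ such that for all small $s$ there is exactly one solution $z(s)$ within distance $\eta$ of $z_0(s)$. It is non-degenerate, analytic in $s$, and at distance $o(1)$ from $z_0(s)$. If $H$ is semialgebraic, or globally subanalytic, then so is $z(s)$.
\end{lem}

\begin{proof}
Along any sequence, the inverse function theorem gives a non-degenerate solution at distance $o(1)$, unique in a ball of fixed radius. This proves existence for all small $s$. If no $\eta$ gave uniqueness, there would be a sequence $s\to0$ with two solutions at distance $o(1)$, which is impossible. Analyticity follows from uniqueness and the implicit function theorem. Over a punctured ball, the graph of $z$ is open and closed in the set of non-degenerate solutions. So it is a union of connected components of that set.
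\end{proof}

\subsection{Construction of the homeomorphism}
For an elementary expression $A$ of exponent $a$ put $\delta_A(x,y)=\tilde A(y)-A(x)$. For $A=\log\mu_j$ put $\delta_A=\tilde\mu_j(y)/\mu_j(x)-1$ and $a=0$. Let $\cR$ be the ring generated by the regular functions of $x$, the regular functions of $y$, and the rational powers of the ratios $\tilde\mu_j(y)/\mu_j(x)$. It is closed under partial differentiation, and
\begin{equation}\label{delta}
\delta_A/\mu^a(x)\in\cR .
\end{equation}

Write $\cT=(T_i)$, and let $a(i)$ be the exponent of $T_i$. For each set $I$ of $n$ indices let $Z_I=\{T_I\}_{\{1,\dots,n\}}$. For $i\in I$ let $X_{I,i}$ be the vector field obtained by leaving the place of $T_i$ in this bracket empty. Where $Z_I\ne0$, the $X_{I,i}/Z_I$ form the frame dual to the $dT_i$, $i\in I$. For a sufficiently divisible even $M$ put
$$
W_i=\frac{\sum_{I\ni i}Z_I^{M-1}X_{I,i}}{\sum_IZ_I^M},\qquad
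\theta_i=\frac{d\varphi(W_i)}{w},\qquad
W=\frac{\sum_i\theta_i^{M-1}W_i}{\sum_i\theta_i^M}.
$$
The first denominator is a unit in adapted charts, by (A2) and (A3). So the $W_i$ are bounded, and $\sum_idT_i\otimes W_i=\id$. By lemma \ref{gradient} the last denominator is a unit too. So $W$ is bounded, and $d\varphi(W)=w$. By the choice of $M$ both denominators are regular. Counting exponents, we see that the fields $\mu^{a(i)}W_i$ and $W/w$ have regular coefficients.

Define two maps with values in $\R^n$ by
\begin{align*}
\Psi_0(x,y)&=\sum_i\delta_{T_i}(x,y)\,W_i(x),\\
\Psi(x,y)&=\Psi_0(x,y)+\frac{\psi(y)-\varphi(x)-d_x\varphi(\Psi_0(x,y))}{w(x)}\,W(x).
\end{align*}
By \eqref{delta} the components of $\Psi$ lie in $\cR$. Moreover,
\begin{equation}\label{conj}
d_x\varphi(\Psi(x,y))=\psi(y)-\varphi(x).
\end{equation}

Regard $\Psi(x,y)$ as a tangent vector at $x$. In a product of matching charts, with coordinates $(v,\tilde v)$, both $\Psi_0$ and $\Psi$ are then bounded. The limit of $\Psi_0$ vanishes on the diagonal. There its derivative in $\tilde v$ is $\sum[dT_i]\otimes[W_i]=\id$. Since $\psi/w(p)$ and $\varphi/w(p)$ have the same limit, the limit of the coefficient of $W$ vanishes to second order on the diagonal. Thus
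\begin{equation}\label{linear}
[\Psi](v,\tilde v)=\tilde v-v+O(|\tilde v-v|^2).
\end{equation}

By lemma \ref{solve}, the equation $\Psi(x,y)=0$ has a unique solution $y=h(x)$ near $\sigma x$. It also has a unique solution $x=h'(y)$ near $\sigma\inv y$. Both maps are Nash outside $0$. In matching charts $\sigma$ and $\sigma\inv$ tend to the identity, so uniqueness gives $h'=h\inv$. Since $|h(x)|\asymp|x|$, setting $h(0)=0$ gives a homeomorphism germ. By \eqref{conj}, $\varphi=\psi\circ h$. By lemma \ref{gradient}, $\varphi$ has an isolated singularity, and hence so has $\psi$.

By \eqref{linear}, the derivative of $h$ at $p$, written in matching charts, tends to the identity. The $n$-vector fields $V_n\partial_{\{1,\dots,n\}}$ and $\tilde V_n\partial_{\{1,\dots,n\}}$ have the same limit, non-zero at $0$, and $\tilde V_n(h(p))/V_n(p)\to1$. Hence $\det Dh\to1$.

\subsection{Images of analytic arcs}
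Only non-constant arcs with $x(0)=0$ have to be considered. In what follows $t$ tends to $0$ \emph{from both sides}. If $A$ is bounded and elementary, then a power of $A(x(t))$ is meromorphic and bounded. So $|A(x(t))|$ has a two-sided limit.

Call two analytic arcs $x(t),y(t)$ \emph{close}, for a given $\sigma$-pair, if the distance between $\sigma x(t)$ and $y(t)$ tends to $0$. Then $\tilde\mu_j(y(t))/\mu_j(x(t))$ is positive, tends to $1$, and has a meromorphic power. So it is an analytic unit. Consequently \emph{every element of $\cR$ is meromorphic in $t$ along $(x(t),y(t))$}.

\begin{lem}\label{analytic}
Let $x(t),y(t)$ be close. Let $H=(H_1,\dots,H_n)$, where each $H_i$ is the product of a monomial $\mu^{a}(x)$ and an element of $\cR$. Suppose that along every sequence $t\to0$, $H$ is bounded in the product of matching charts at $x(t)$ and $\sigma x(t)$. Suppose also that $[H](0,0)=0$ and that both partial derivatives of $[H]$ at $(0,0)$ are invertible. Then the solution $z(t)$ of $H(x(t),z)=0$ near $y(t)$ is an analytic arc. So is the solution of $H(z,y(t))=0$ near $x(t)$.
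\end{lem}

\begin{proof}
The two cases are alike, and we treat the first. By lemma \ref{solve}, $z(t)$ is well defined and subanalytic. Let $\omega(t)=H(x(t),y(t))$. It is subanalytic and tends to $0$, so $\omega(t)=O(|t|^\kappa)$ for some $\kappa>0$. Let $K_t$ be the local inverse of $H(x(t),\cdot)$ that sends $\omega(t)$ to $y(t)$. Then
$$
z(t)=K_t(0)=y(t)+\sum_{j\ge1}C_j(t),\qquad C_j(t)=\frac1{j!}D^jK_t(\omega(t))\,(-\omega(t))^j .
$$
Along any sequence $t\to0$, the maps $K_t$ are holomorphic on balls of fixed radius, with values in a bounded subset of $\C^n$. By the Cauchy inequalities, for every $m$,
\begin{equation}\label{asymptotic}
z(t)-y(t)-\sum_{j\le m}C_j(t)=O(|t|^{\kappa(m+1)}).
\end{equation}

The vectors $C_j(t)$ do not change when the equations are multiplied by non-zero constants depending on $t$. Divide each $H_i$ by the value of its monomial at $x(t)$. Then all partial derivatives of the equations at $(x(t),y(t))$ become meromorphic in $t$. Each $C_j$ is a polynomial in these derivatives and the inverse of the Jacobian determinant, so it is meromorphic too.

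By \eqref{asymptotic}, the convergent Puiseux expansions of $z(t)$ for $t>0$ and for $t<0$ are given by one series in integer powers of $t$. Since $z(t)\to0$, the arc is analytic.
\end{proof}

The next lemma plays the role that the invariance of Puiseux pairs plays in \cite{KP3}.

\begin{lem}\label{close}
For a $\sigma$-pair obtained from the initial pair by refinements, every analytic arc $x(t)$ is close to an analytic arc $y(t)$, and conversely.
\end{lem}

\begin{proof}
By symmetry we may suppose that $x(t)$ is given. For the initial pair take $y=x$. Let $x,y$ be close for some pair, and consider its refinement. If $\mu(x(t))$ has a non-zero limit, then the charts along the arc do not change, and $x,y$ remain close.

Otherwise one ladder of $\Lambda$ is valid along all sequences $x(t)$, $t\to0$. Apply lemma \ref{analytic}, for the old pair, to $H_i=\delta_{u_i}$. We obtain an analytic arc $z(t)$, at distance $o(1)$ from $\sigma x(t)$ in the old metric, with $\tilde u_i(z(t))=u_i(x(t))$. The functions $u_i/\mu^{c_i}$ belong to $\cT'$, so
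$$
\tilde u_i(z(t))-\tilde u_i(\sigma x(t))=u_i(x(t))-\tilde u_i(\sigma x(t))=o\big(\mu(x(t))^{c_i}\big).
$$
By \eqref{rescaled}, the coordinates of $z(t)$ in the new chart at $\sigma x(t)$ tend to $0$. Thus $x,z$ are close for the refinement.
\end{proof}

Now let $x(t)$ be an analytic arc, and take $y(t)$ close to it. Choose $I$ such that $Z_I(x(t))\not\to0$. The functions $H_i=d_xT_i(\Psi(x,y))$, $i\in I$, satisfy the hypotheses of lemma \ref{analytic}, by \eqref{linear}. In the charts their common zeros are those of $\Psi$. Hence $h(x(t))$ is analytic. Starting from $y(t)$ instead, we see that $h\inv(y(t))$ is analytic. This completes the proof of proposition \ref{homeo}.
\qed

\subsection{End of proof of theorem \ref{main}}
Recall that $D\sigma(0)=\id$. Suppose first that $f$ and $g$ are polynomials. Apply proposition \ref{resolve}(b) to $F=f$, $G=g$, and then proposition \ref{homeo} to $\varphi=f$, $\psi=g$. The resulting $h$ is an arc-analytic equivalence with $\det Dh\to1$. It is blow-analytic by lemma \ref{blow}.

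In general, lemma \ref{polynomial} gives $f=P\circ\tau$ and $g=\tilde P\circ\tilde\tau$. The polynomials $P,\tilde P$ have isolated singularities. They are conjugate by the $C^1$ diffeomorphism $\tilde\tau\sigma\tau\inv$, which is tangent to the identity. Let $h_0$ be the homeomorphism just constructed for them. Then $h=\tilde\tau\inv h_0\tau$ has all the required properties.
\qed

\section{Arbitrary singularities}\label{arbitrary}

\subsection{Proof of theorem \ref{jets}}
Choose $N$ with $2N>r$, and let $P,\tilde P$ be the Taylor polynomials of $f,g$ of degree $2N$. The maps
$$
F=(P,|x|^{2N}),\qquad G=(\tilde P,|x|^{2N})
$$
satisfy \eqref{approx} and have isolated zeros. Take the $\sigma$-pair given by proposition \ref{resolve}(a). For $a\in\R$ put
$$
\varphi=P-a|x|^{2N},\qquad\psi=\tilde P-a|x|^{2N}.
$$
These polynomials have the same $r$-jets as $f$ and $g$. In matching charts $\varphi/w$ and $\psi/\tilde w$ are bounded and have the same limit. By proposition \ref{homeo} and lemma \ref{blow}, it suffices to find $a$ for which this limit never has a critical zero at $0$.

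Suppose that it has one along $p$. Since $[F/w](0)\neq0$, the function $|x|^{2N}/w$ is then a unit. So $\theta=P/|x|^{2N}$ satisfies
$$
\theta(p)\to a,\qquad\|d\theta(p)\|\to0 .
$$
Suppose that every $a$ admits such a sequence. By semialgebraic choice there is a semialgebraic map $x(a,t)\ne0$, $t>0$, along which $|x|$, $|\theta-a|$ and $\|d\theta\|$ are smaller than $t$.

We use the Puiseux theorem with parameters \cite{pawlucki}. It gives an interval of values of $a$ on which, for small $t$, each of finitely many given semialgebraic functions of $(a,t)$ is either zero or a rational power of $t$ times an analytic unit in $(a,t^{1/m})$. Apply it to the components of $x(a,t)$ and to the values of $\theta$, of the $\mu_j$ and of the elementary members of $\cT$. The last are bounded. It follows that $\partial_aT(x(a,t))$ is bounded as $t\to0$ for every $T\in\cT$. So $\|\partial_ax\|$ is bounded, and
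$$
|\partial_a\theta(x(a,t))|\le\|d\theta\|\,\|\partial_ax\|\to0 .
$$
But $\theta(x(a,t))$ is analytic in $(a,t^{1/m})$ and equals $a$ for $t=0$, so this derivative tends to $1$. The contradiction proves the theorem.
\qed

\subsection{Proof of corollary \ref{zeta}}
The Fukui invariants of $f$ are the sets of orders of $f\circ\gamma$, where $\gamma$ runs through the analytic arcs at $0$, possibly with a prescribed sign of $f\circ\gamma$. Their elements not exceeding $r$ depend only on the $r$-jet of $f$, and $\infty$ is always attained by the constant arc. The coefficients of degree at most $r$ of the zeta functions are defined by conditions on $f\circ\gamma$ modulo $t^{r+1}$. So they too depend only on the $r$-jet.

The Fukui invariants and the zeta functions of \cite{KP1} are blow-analytic invariants \cite{fukui,KP1,KP2}. The zeta functions of Fichou and Campesato are invariants of arc-analytic equivalence \cite{campesato}. It remains to apply theorem \ref{jets} for every $r$.
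\qed

\end{document}
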